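\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ep}{\varepsilon}
\newcommand{\J}{\mathcal J}
\newcommand{\vb}{\overline v}
\newcommand{\vs}{v^\sharp}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dist}{dist}

\title[Dislocation dynamics on several slip planes]{Crystal dislocation dynamics on several slip planes: annihilation, locks and barriers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We derive two-dimensional discrete dislocation dynamics from the evolutionary Peierls--Nabarro model with finitely many slip planes, parallel or crossing, in an anisotropic elastic crystal. This system has no comparison principle. The initial data need not be well prepared, and the results hold for all times.

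In the limit, finitely many dislocations glide under the Peach--Koehler forces, they annihilate when they collide, and their reactions at the crossings obey Frank's rule. For parallel planes this determines the limit uniquely. For crossing planes, we prove that two attracting dislocations form a permanent lock at an explicit time, and that no applied stress can push a lone dislocation through a crossing.
\end{abstract}
\maketitle

\section{Introduction}

Metals deform plastically because the dislocations of their lattice glide. This happens on many slip planes at once, and the interaction between different planes produces the structures that survive for long times, such as dipoles, walls and immobile junctions, see \cite{HL}. A standard mesoscopic description is two-dimensional discrete dislocation dynamics, see \cite{VN}. There, dislocations are points gliding on a finite family of lines, and the outcome of their encounters is prescribed by additional rules. In this paper we derive the law of motion, together with rules for the encounters, from a microscopic model of Peierls--Nabarro type. Related models are used in \cite{Ngan,WJCK}.
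\medskip

The crystal is invariant in the third direction, so that a slip plane is seen as a line in $\R^2$. We fix finitely many distinct lines $\Gamma_k=\{p_k+se_k:s\in\R\}$, with $|e_k|=1$, and Burgers vectors $b_k\in\R^3\setminus\{0\}$ parallel to the planes $\Gamma_k\times\R$. We write $\Gamma$ for the disjoint union of the lines and $\J\subset\R^2$ for the set of their crossings. Derivatives on $\Gamma$ are taken with respect to $s$, and distances are measured in $\R^2$. We suppose that
\begin{equation}\label{indep}
\text{the Burgers vectors of the lines through any crossing are linearly independent.}
\end{equation}
For edge dislocations, where $b_k=(e_k,0)$, this says that no three lines are concurrent.

The elastic energy density is $\frac12\mathcal E(\beta)$, where $\mathcal E$ is a quadratic form in $\beta\in\R^{3\times2}$, comparable to the squared norm of the symmetric part of $(\beta\,|\,0)$. The interaction of two dislocations is given by the symmetric matrix $G(x)$ with Fourier transform
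\begin{equation}\label{Ghat}
B\cdot\widehat G(\vartheta)B:=\min\{\mathcal E(\beta):\ \beta\vartheta^\perp=B\}.
\end{equation}
The function $\widehat G$ is smooth, even and $(-2)$-homogeneous, and \eqref{Ghat} vanishes only if $B$ is parallel to $(\vartheta,0)$. Hence
$$G(x)=-A\log|x|+G_0(x/|x|),$$
with $A$ positive definite and $G_0$ smooth and even. We set $Q(B):=B\cdot AB$ and $Q_k:=Q(b_k)$. For edge dislocations in an isotropic crystal one has, in suitable units,
\begin{equation}\label{iso}
G(x)=-\log|x|\,\mathrm{Id}+x\otimes x/|x|^2 .
\end{equation}

For $x\in\Gamma_k$, $y\in\Gamma_l$ and a slip function $v:\Gamma\to\R$, let
$$K(x,y):=b_k\cdot G(x-y)b_l,\qquad Lv(x):=-\,\mathrm{PV}\!\int_\Gamma\partial_xK(x,y)\,v'(y)\,dy .$$
We study the problem
\begin{equation}\label{PN}
\begin{cases}
\partial_tv_\ep=\dfrac1\ep\Big(-Lv_\ep-\dfrac1\ep W'(v_\ep)+\sigma(t,x)\Big)&\text{in }(0,+\infty)\times\Gamma,\\
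v_\ep(0,\cdot)=v_\ep^0&\text{on }\Gamma.
\end{cases}
\end{equation}
For $\sigma\equiv0$ this is the gradient flow of
$$E_\ep(v):=\frac12\iint K(x,y)v'(x)v'(y)\,dx\,dy+\frac1\ep\int_\Gamma W(v).$$
The potential, which may differ from line to line, and the applied stress satisfy
\begin{equation}\label{Wass}
\begin{cases}
W\in C^{3,\alpha}(\R)\text{ is $1$-periodic},\quad W=0\text{ on }\Z,\quad W>0\text{ on }\R\setminus\Z,\quad W''(0)>0,\\
\sigma\in C^1([0,+\infty)\times\Gamma)\text{ vanishes for $x$ outside a bounded set.}
\end{cases}
\end{equation}
We fix a smooth function $\vb$ on $\Gamma$ that equals an integer constant near each end of each line. Of the initial data we only ask that, for some $M>0$,
\begin{equation}\label{data}
v^0_\ep-\vb\in H^{1/2}(\Gamma),\qquad\|v_\ep^0-\vb\|_{L^2}\le M,\qquad E_\ep(v_\ep^0)\le M|\log\ep| .
\end{equation}
Conditions \eqref{indep}, \eqref{Wass} and \eqref{data} are in force throughout the paper.

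The layer solution $u_k$ of $\Gamma_k$ and its mobility $\gamma_k$ are defined by
\begin{equation}\label{layer}
\pi Q_k(-\Delta)^{1/2}u_k+W'(u_k)=0,\quad u_k'>0,\quad u_k(-\infty)=0,\quad u_k(0)=\tfrac12,\quad u_k(+\infty)=1,
\end{equation}
and $\gamma_k:=\big(\int_\R(u_k')^2\big)^{-1}$. Any finite superposition of layers $u_k(\pm(s-s_i^0)/\ep)$ satisfies \eqref{data}.
\medskip

For a single line with $Q_1=1$, problem \eqref{PN} is the classical evolutionary Peierls--Nabarro equation. Gonz\'alez and Monneau \cite{GM} showed that equally oriented layers move, as $\ep\to0$, like repelling particles, and other fractional orders were treated in \cite{DPV,DFV}. Patrizi and Valdinoci studied opposite orientations and collisions in \cite{PV1,PV2}. Their paper \cite{PV3} on the long-time behavior of any number of layers is our starting point. Convergence through all collisions was then proved by van Meurs and Patrizi \cite{MP}, building on \cite{MPP}. Curved fronts are considered in \cite{PVa,HP}.

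All these works concern one slip plane, and their convergence proofs rest on the comparison principle. For several planes we know of static $\Gamma$-convergence results, such as \cite{CG,vM}, but of no derivation of the dynamics. The numerical study \cite{HJM} indicates that the choice of collision rules matters even at the macroscopic scale. There are two obstacles. The kernel $\partial_x\partial_yK$ that couples different lines changes sign in general, so \eqref{PN} has no comparison principle. Moreover, at a crossing the coupling is as singular as the principal part of $L$.

We treat three situations:
\begin{itemize}
\item an arbitrary family of lines, for which we obtain the law of motion and the rules for the encounters;
\item parallel lines, for which these rules determine the limit;
\item crossing lines, for which we find two effects that do not exist on one plane.
\end{itemize}

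\subsection{The general case}
Let $v$ be an integer-valued step function on $\Gamma$. Its Burgers vector at $z\in\R^2$ is $B(z):=\sum_km_kb_k$, where $m_k$ is the jump of $v$ at $z$ along $\Gamma_k$. A jump $\zeta=\pm1$ at a point $x=p_k+se_k\notin\J$ is called a \emph{free dislocation}. The Peach--Koehler law for its motion is
\begin{equation}\label{ODE}
\dot s=\gamma_k\,\mathcal F,\qquad\mathcal F:=-\sum_{z\ne x}\zeta\, b_k\cdot\partial_{e_k}G(x-z)B(z)-\zeta\,\sigma(t,x),
\end{equation}
where the sum includes the crossings. We also introduce the measure
$$\nu[v]:=\frac12\sum_zQ(B(z))\,\delta_z .$$

\begin{thm}\label{main}
Every sequence $\ep\to0$ has a subsequence along which the solutions of \eqref{PN} converge in $C([0,T];L^1_{loc}(\Gamma))$, for every $T$, to a function $v$. Each $v(t)$ is an integer-valued step function that equals $\vb$ near infinity. For $t\le T$ its jumps are bounded in number, size and position. Moreover, the following hold.
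\begin{itemize}
\item[(i)] \emph{Motion.} For $t>0$, every jump outside $\J$ is a free dislocation. It moves according to \eqref{ODE} until it meets another dislocation or a crossing.
\item[(ii)] \emph{Annihilation.} Finitely many collisions take place outside $\J$ during $(0,T]$. The colliding dislocations have alternating signs. Exactly one of them survives if their number is odd, and none otherwise. No dislocation is created outside $\J$ at a positive time. At $t=0$, a point outside $\J$ where $v(0)$ jumps by $m\in\{0,\pm1\}$ emits exactly $|m|$ dislocations.
\item[(iii)] \emph{Frank's rule.} If a null set of times is disregarded, $t\mapsto\nu[v(t)]$ has one-sided limits $\nu(t\pm)$, and
$$\nu(t+)\le\nu(t-)\quad\text{as measures, for all }t>0 .$$
Equality holds for all but finitely many $t\le T$. The total mass is nonincreasing and does not exceed $\limsup E_\ep(v_\ep^0)/|\log\ep|$.
\end{itemize}
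\end{thm}

At a crossing, (iii) says that the sum of $Q(B)$ over the products of a reaction is at most the sum over the reactants. This is the classical criterion of Frank, see \cite{HL}.

\subsection{The parallel case}
If $\J=\varnothing$, the \emph{dynamics with annihilation} is defined as follows. One solves \eqref{ODE} up to the first collision, replaces each colliding group by its net jump, and starts again.

\begin{thm}\label{parallel}
Suppose that the lines are parallel, and that $v_\ep^0$ converges in $L^1_{loc}$ to a step function with jumps $\pm1$. Then the dynamics with annihilation starting from these jumps is defined for all times. The whole family $v_\ep$ converges to the corresponding step function in $C([0,T];L^1_{loc}(\Gamma))$, for every $T$.
\end{thm}

Thus single-slip discrete dislocation dynamics is the limit of \eqref{PN}, with no restriction on the signs or on the multiplicity of the collisions. Its long-time behavior differs from the one on a single line, where two or more particles are never at rest, see \cite[Corollary 1.7]{PV3}. For instance, take \eqref{iso} and two opposite dislocations of mobility $\gamma$ on lines at distance $h$. Their offset solves $\dot z=-2\gamma z(z^2-h^2)/(z^2+h^2)^2$, so the dipoles $z=\pm h$ are stable equilibria.

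\subsection{The crossing case}
Frank's rule may allow several outcomes of a reaction, and we do not claim that the limit is always unique when $\J\ne\varnothing$. The rule does settle the basic reaction, which is the formation of an immobile junction, or Lomer lock.

\begin{thm}\label{lock}
Consider two lines with $p_1=p_2=0$ and $Q_1=Q_2$, and let $\sigma\equiv0$. Let $v_\ep^0=u_k(\zeta_k(s-s_k^0)/\ep)$ on $\Gamma_k$, where $\zeta_k=\pm1$ and $s^0_k\neq0$. Suppose that $\mu:=-\zeta_1\zeta_2\,b_1\cdot Ab_2>0$, and set
$$T_c:=\frac1{2\mu}\Big(\frac{(s_1^0)^2}{\gamma_1}+\frac{(s^0_2)^2}{\gamma_2}\Big).$$
Let $v_{lock}$ be the indicator function of $\{\zeta_ks>0\}$ on $\Gamma_k$. Then, in every limit, the two dislocations first meet at the origin at time $T_c$. Furthermore,
\begin{equation}\label{forever}
\lim_{\ep\to0}\ \sup_{t\ge T_c}\ \|v_\ep(t)-v_{lock}\|_{L^1(\Gamma\cap B_R)}=0\qquad\text{for every }R .
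\end{equation}
If any stress as in \eqref{Wass} is switched on at a time later than $T_c$, the limit stays equal to $v_{lock}$.
\end{thm}

The supremum in \eqref{forever} runs over an infinite time interval, so the lock is permanent also for fixed small $\ep$. Our last result shows that even an empty crossing is an obstacle.

\begin{thm}\label{barrier}
Suppose that $Q_k=\min_lQ_l$. Let $v_\ep^0=u_k((s-s^0)/\ep)$ on $\Gamma_k$ and $v_\ep^0=0$ on the other lines. Then every limit has exactly one jump, at a point $x(t)\in\Gamma_k$. If $\Gamma_l$ crosses $\Gamma_k$ at $p$ and the function $b_l\cdot Gb_k$ is not constant, then $x(t)$ never passes from one side of $p$ to the other, whatever the stress $\sigma$.
\end{thm}

The last assumption only says that the two slip systems interact, and it always holds for \eqref{iso}. Heuristically, the core lowers its energy by spreading onto the second plane, like the nonplanar cores of \cite{Ngan}. As a consequence, the rule that lets a dislocation pass freely through an unoccupied crossing is \emph{not} the limit of \eqref{PN}.

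\subsection{The dissipation estimate}
Our substitute for the comparison principle is a bound on the dissipation rate $D=\ep\|\partial_tv_\ep\|^2_{L^2}$. An annihilation dissipates an energy of order $|\log\ep|$. Nevertheless, we prove that
\begin{equation}\label{Dtheta}
\int_0^TD^\theta\,dt\le C_{\theta,T}\qquad\text{for all }\theta\in(0,1),\text{ uniformly in }\ep.
\end{equation}
The reason is that $E_\ep$ always lies within $C\log(2+D)$ of $|\log\ep|\,\mathcal Q$, where $\mathcal Q$ is a finite set.

The idea of passing through collisions by means of Pohozaev identities and energy quantization comes from the Ginzburg--Landau heat flow. It is due to Bethuel, Orlandi and Smets \cite{BOS1,BOS2} and to Serfaty \cite{Se}. An energy method for boundary vortices before collisions is in \cite{Ku}. In our setting the energy is nonlocal, the motion is confined to a network, and we have no $H^1$ estimate at the crossings.
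\medskip

Section \ref{prelim} contains the tools. Theorem \ref{main} is proved in Section \ref{secmain}, Theorems \ref{parallel} and \ref{lock} in Section \ref{seclock}, and Theorem \ref{barrier} in Section \ref{secbarrier}. The proof of Proposition \ref{structure} is postponed to the Appendix.

\section{Preliminary observations}\label{prelim}

\subsection{Toolbox}
We take $\ep$ small and put $\Lambda:=|\log\ep|$. Constants do not depend on $\ep$, and $a\lesssim b$ means $a\le Cb$. The norm and scalar product of $L^2(\Gamma)$ are $\|\cdot\|$ and $\la\cdot,\cdot\ra$. We set
$$[v]^2:=\sum_k\iint_{\Gamma_k\times\Gamma_k,\ |s-t|<1}\frac{|v(s)-v(t)|^2}{|s-t|^2}\,ds\,dt,\qquad Y_r:=\{x\in\Gamma:\dist(x,Y)\le r\}.$$
The Hilbert transform is $H$, so that $(-\Delta)^{1/2}=H\partial_s$. The part of $L$ that acts within $\Gamma_k$ is $\pi Q_kH\partial_s$.

A \emph{state} is a function $v$ with $v-\vb\in H^{1/2}(\Gamma)$. We associate with it
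$$P:=\ep^{-1}W(v)\,ds,\qquad|P|:=P(\Gamma),\qquad F:=Lv+\ep^{-1}W'(v).$$

By \cite{CS}, problem \eqref{layer} has a unique solution, it is of class $C^2$, and $u_k'$ is comparable to $(1+s^2)^{-1}$. On $\Gamma_k$ we define $\Psi\in C^1(\R)$ by requiring that $\Psi(0)=0$, that $\Psi'$ be $1$-periodic and that $\Psi'(u_k)=u_k'$. Then $\Psi(m)=m/\gamma_k$ for $m\in\Z$. We also fix a smooth nondecreasing $\Phi$ that vanishes near $0$ and satisfies $\Phi(\cdot+1)=\Phi+1$. We have
\begin{equation}\label{sqrtW}
|W'|+\Psi'+\Phi'+|\Phi-\mathrm{id}|\lesssim\sqrt W .
\end{equation}
Finally, $\delta_0\in(0,\frac14)$ is such that $W''>0$ on $[-\delta_0,\delta_0]$.

\begin{lem}\label{form}
\emph{(a)} We have $\|Lg\|\lesssim\|g'\|$. The symmetric form $a(h,\tilde h):=\la Lh,\tilde h\ra$ is continuous on $H^{1/2}(\Gamma)$, and $a(h,h)\ge c[h]^2$.

\emph{(b)} If $\chi:\R^2\to[0,1]$ is $(C/R)$-Lipschitz, then $|a(h,\chi^2h)-a(\chi h,\chi h)|\lesssim\|h\|^2/R$.

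\emph{(c)} Every state satisfies $|P|+c[v]^2\le E_\ep(v)+C\log(2+\|v-\vb\|)$.
\end{lem}

\begin{proof}
(a) Between crossing lines, with $s,t$ measured from the crossing, $|\partial_xK|\lesssim(|s|+|t|)^{-1}$, and Hilbert's inequality applies. Between parallel lines, $\partial_xK$ is a bounded convolution kernel of the form $c/s+O(s^{-2})$ at infinity. So $\|Lg\|\lesssim\|g'\|$, and the continuity of $a$ follows by duality and interpolation.

Let $h\in C_c^\infty(\Gamma)$. By \eqref{Ghat} and Plancherel's theorem, $a(h,h)=\int_{\R^2}\mathcal E(\beta)$ for a field $\beta$ whose curl is $\sum_k h'b_k\,ds|_{\Gamma_k}$. Off the lines $\beta=\nabla U$, where $U$ jumps by $\pm hb_k$ across $\Gamma_k$. Take a disc centered on $\Gamma_k$ such that all the lines meeting it pass through its center, and let $e^2$ be the integral of $\mathcal E(\beta)$ over it. By Korn's inequality, in each sector of the disc $U$ is within $Ce$, in $H^1$, of an infinitesimal rigid motion. The normal component of $U$ does not jump. Hence, by the trace theorem, the rotations of adjacent sectors differ by at most $Ce$. After subtracting one rotation, $\nabla U$ is therefore bounded by $Ce$ in $L^2$ of the disc.

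By \eqref{indep} there is $b^*\in\R^3$ with $b^*\cdot b_k=1$ that is orthogonal to the Burgers vectors of the other lines through the center. Then $b^*\cdot U$ belongs to $H^1$ of both half discs bounded by $\Gamma_k$, and its jump is $\pm h$. So the $H^{1/2}$ seminorm of $h$ on the diameter is at most $Ce$. We sum over a covering of $\Gamma_k$ by such discs, with finitely many radii and bounded overlap, and get $[h]^2\lesssim a(h,h)$.

(b) Smooth functions with compact support in $\Gamma\setminus\J$ are dense in $H^{1/2}$. For them, the difference equals $\frac12\iint(\chi(x)-\chi(y))^2\partial_x\partial_yK\,h(x)h(y)$. This kernel is $O(\min\{R^{-2},|x-y|^{-2}\})$, and Schur's test applies.

(c) The first term $E_{el}$ of the energy extends to all states by continuity, and
\begin{equation}\label{Eel}
E_{el}(v)-E_{el}(\tilde v)=\la L\tilde v,v-\tilde v\ra+\tfrac12a(v-\tilde v,v-\tilde v)=\tfrac12\la Lv+L\tilde v,v-\tilde v\ra .
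\end{equation}
Take $\tilde v(s)=\vb(s/R)$ with $R=(2+\|v-\vb\|)^2$. Then $|E_{el}(\tilde v)|\lesssim\log R$, $\|L\tilde v\|+[\tilde v]\lesssim R^{-1/2}$ and $\|v-\tilde v\|\lesssim R^{1/2}$. Now use (a).
\end{proof}

By (a), $L$ defines a nonnegative self-adjoint operator in $L^2(\Gamma)$ with form domain $H^{1/2}(\Gamma)$. In the unknown $w=v_\ep-\vb$, the other terms of \eqref{PN} are globally Lipschitz in $L^2$. By standard theory there is a unique solution, with $w\in C([0,T];H^{1/2})$ and $\partial_tw,Lw\in L^2(0,T;L^2)$ for every $T$. It satisfies
\begin{equation}\label{enid}
E_\ep(v_\ep(t))+\int_0^tD=E_\ep(v^0_\ep)+\mathcal W_\ep(t),\qquad\mathcal W_\ep(t):=\int_0^t\la\sigma,\partial_tv_\ep\ra .
\end{equation}

We measure the oscillation of a state at scale $r\in(0,1]$ by
$$\omega(r):=\inf\big\{r^{1/2}\|g'\|+r^{-1/2}\|h\|:\ v=g+h\big\}.$$
In any decomposition with $g',h\in L^2$, we have $h\in H^{1/2}$.

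\begin{lem}\label{osc}
Let $v$ be a state with $Lv\in L^2$.

\emph{(a)} We have $\omega(r)^2+\int_0^1\omega(\rho)^2\,\frac{d\rho}\rho\lesssim[v]^2$. Also, $\omega(r)\lesssim\int|g_0'|+r^{-1/2}\|v-g_0\|$ for every $g_0$ of bounded variation.

\emph{(b)} For every interval $I$ of length $O(r)$ there is $c_I\in\R$ with $\int_I|v-c_I|^2\lesssim r\,\omega(r)^2$.

\emph{(c)} If $\rho\le r$, then $\omega(\rho)^2\lesssim\omega(r)^2+r\|Lv\|^2$.

\emph{(d)} Let $\xi:\Gamma\to\R$ vanish at the crossings, with $|\xi|\le1$ and $|\xi'|\le C/r$. Then $\xi v'\in L^2$ and
$$\|\pi Q_kH(\xi v')-\xi Lv\|_{L^2(\Gamma_k)}\lesssim r^{-1/2}\omega(r).$$
In particular, $\|\xi v'\|\lesssim\|\xi Lv\|+r^{-1/2}\omega(r)$, and $v$ is continuous outside $\J$.
\end{lem}

\begin{proof}
(a) Taking for $g$ the mollification of $v$ at scale $r$ gives $\omega(r)^2\lesssim r^{-2}\int_{|z|<r}\|v(\cdot+z)-v\|^2dz$. This implies the first claim. For the second, mollify $g_0$.

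Now let $v=g+h$ be almost optimal for $\omega(r)$. The oscillation of $g$ on $I$ is $O(\omega(r))$, which gives (b). By Lemma \ref{form},
$$[h]^2\lesssim\la Lv-Lg,h\ra\lesssim r\|Lv\|^2+\omega(r)^2 .$$
So (c) follows by applying the first estimate in (a) to $h$.

(d) The contribution of $g$ is $O(\|g'\|)$. On $\Gamma_k$,
\begin{equation}\label{comm}
\pi Q_kH(\xi h')-\xi Lh=\pi Q_k[H,\xi]h'-\xi\sum_{l\ne k}\int_{\Gamma_l}\partial_x\partial_yK\,h(y)\,dy .
\end{equation}
Calder\'on's commutator estimate \cite{Ca} states that $\|[H,\xi]h'\|\lesssim\|\xi'\|_\infty\|h\|$. The kernel of the last term is $O(r^{-1}(|s|+|t|)^{-1})$ for crossing lines, because $\xi$ vanishes at the crossing. For parallel lines it is $O((1+|x-y|)^{-2})$. So \eqref{comm} has norm $O(\|h\|/r)$, first for smooth $h$ and then by density.
\end{proof}

We come to the Pohozaev identity. For $\xi\in C^\infty(\Gamma)$, let $X:=\xi e_k$ on $\Gamma_k$. We call $\xi$ \emph{$r$-admissible} if $\xi'$ has compact support, $|\xi|\le C$, $|\xi^{(j)}|\le Cr^{1-j}$ for $j=1,2,3$, and for each $p\in\J$ there is a constant $c_p$ with $X(x)=c_p(x-p)$ on $\Gamma\cap B_r(p)$. For $x\in\Gamma_k$ and $y\in\Gamma_l$ we put
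$$\kappa(x,y):=-\xi(x)\partial_xK-\xi(y)\partial_yK=-b_k\cdot\big((X(x)-X(y))\cdot\nabla\big)G(x-y)\,b_l .$$
On one line, $\kappa=Q_k(\xi(s)-\xi(t))/(s-t)$. If $X(x)-X(y)=c(x-y)$, then $\kappa=c\,b_k\cdot Ab_l$. So $\kappa$ is smooth on $\Gamma\times\Gamma$, also at the crossings. With $d=|x-y|$ we have $|X(x)-X(y)|\lesssim d$, and differentiation gives
\begin{equation}\label{kappa}
|\kappa|\lesssim\min\Big\{1,\frac{\|\xi\|_\infty}d\Big\},\quad
|\partial_y\kappa|\lesssim\min\Big\{\frac1{r+d},\ \frac{|\xi'(y)|}d+\frac{\|\xi\|_\infty}{d^2}\Big\},\quad
|\partial_x\partial_y\kappa|\lesssim\frac1{(r+d)^2}.
\end{equation}
In particular, the last two kernels define bounded operators on $L^2$, and the norm of the last one is $O(1/r)$.

\begin{lem}\label{poho}
Let $v=g+h$ be a state with $g',h,Lv\in L^2$, and let $\xi$ be $r$-admissible. Then
\begin{equation}\label{pohoeq}
\int\xi'\,dP=\la Lg,\xi g'\ra-\iint\partial_y\kappa\,g'(x)h(y)+\frac12\iint\partial_x\partial_y\kappa\,h(x)h(y)-\la F,\xi v'\ra .
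\end{equation}
If $g'$ has compact support, then $\la Lg,\xi g'\ra=\frac12\iint\kappa\,g'(x)g'(y)$.
\end{lem}

\begin{proof}
Since $\ep^{-1}\la W'(v),\xi v'\ra=-\int\xi'dP$, we have to expand $\la Lv,\xi v'\ra$. Symmetrization gives the last assertion. For $h\in H^1$ it also gives
$$\la Lg,\xi h'\ra+\la\xi Lh,g'\ra=-\iint\partial_y\kappa\,g'(x)h(y).$$
This extends to our $h$ by mollification. Indeed, $\xi h'$ is approximated in $L^2$ by Friedrichs' lemma, and then so is $\xi Lh$, by \eqref{comm}.

For the remaining term, let $h_\tau$ be the composition of $h$ with the flow of $X$. Then
$$a(h_\tau,h_\tau)-a(h,h)=\int_0^\tau\!\!\iint\partial_x\partial_y\kappa\;h_\theta(x)h_\theta(y)\,d\theta ,$$
first for smooth $h$ and then by density. Since $a\ge0$, the left-hand side is at least $2\la Lh,h_\tau-h\ra$, with equality at $\tau=0$. Both expressions are differentiable at $\tau=0$, because $Lh,\xi h'\in L^2$. So their derivatives agree, that is, $2\la Lh,\xi h'\ra=\iint\partial_x\partial_y\kappa\,h(x)h(y)$.
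\end{proof}

\subsection{Equilibria and collisions on one line}
The next lemma is a variant of the Modica-type estimate and of the uniqueness theorem in \cite{CS}.

\begin{lem}\label{class}
Let $V'\in L^2(\R)$, $W(V)\in L^1(\R)$ and $\pi Q_kHV'+W'(V)=0$. Then $V$ is an integer constant, or $V=m+u_k(\pm(\cdot-s_0))$ with $m\in\Z$.
\end{lem}

\begin{proof}
The function $V$ has integer limits at $\pm\infty$, and the equation gives $V'\in H^2$. We apply the identity $(Hf)^2-f^2=2H(fHf)$ to $f=V'$ and get
$$(V')^2-(HV')^2=\frac2{\pi Q_k}(-\Delta)^{1/2}W(V).$$
At a point where $V\in\Z$, the left-hand side is nonnegative, because $HV'=0$ there. The right-hand side is negative at such a point, unless $W(V)\equiv0$. So we may assume that $0<V<1$. We may also assume that $V(-\infty)=0$, since otherwise we consider $1-V$ and $W(1-\cdot)$.

Let $u^\tau=u_k(\cdot+\tau)$. At a positive maximum of $V-u^\tau$ we have $W'(V)<W'(u^\tau)$. So at that point $V$ and $u^\tau$ cannot both be $\delta_0$-close to the same integer. This shows that $V\le u^\tau$ for large $\tau$. It also shows that if $V<u^{\tau_0}$ everywhere, then $V\le u^\tau$ for $\tau$ near $\tau_0$. Hence, for the least $\tau$ with $V\le u^\tau$, the two graphs touch. By the strong maximum principle they coincide.
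\end{proof}

Part (a) below is the case of the half Laplacian in \cite[Corollary 1.7]{PV3}. The argument for (b) is that of \cite{MPP}, with a bounded force added.

\begin{lem}\label{particles}
Let $n\ge2$ and $\zeta_1,\dots,\zeta_n\in\{\pm1\}$, and put $m=\sum\zeta_i$.

\emph{(a)} There are no $s_1<\dots<s_n$ with $\sum_{j\ne i}\zeta_j/(s_i-s_j)=0$ for all $i$.

\noindent Now let $s_1<\dots<s_n$ solve $\dot s_i=c\sum_{j\ne i}\zeta_i\zeta_j/(s_i-s_j)+O(1)$ in $(t_1,t_2)$, with $c>0$.

\emph{(b)} If $s_n-s_1\to0$ as $t\to t_2$, then the signs alternate. In particular $|m|\le1$.

\emph{(c)} If $s_n-s_1\to0$ as $t\to t_1$, then $m^2\ge n$.
\end{lem}

\begin{proof}
(a) The function $R(s)=\sum\zeta_i/(s-s_i)$ would satisfy $R^2=\sum(s-s_i)^{-2}$. Then $R$ has no real zero, so the signs alternate and $|m|\le1$. But letting $s\to\infty$ gives $m^2=n$.

(b) Otherwise, let $d(t)$ be the least distance between two neighbors of equal sign. Take a pair that realizes it, say a positive one. For almost every $t$,
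$$\dot d=\frac{2c}d-c\sum_j\zeta_j\varphi(d_j)+O(1),\qquad\varphi(x):=\frac1x-\frac1{x+d},$$
where $d_j$ is the distance from the pair of the $j$th remaining particle. Move outwards on one side. Since $\varphi$ decreases, a negative particle followed by a positive one contributes a negative amount to the sum. Every other positive particle is at distance at least $d$ from its predecessor. So one side contributes at most $\sum_{i=1}^n\varphi(id)=\frac n{(n+1)d}$. Thus $\dot d\ge\frac{2c}{(n+1)d}-C$, and $d$ cannot tend to zero.

(c) With $\bar s$ the mean position, $\frac d{dt}\sum(s_i-\bar s)^2=c(m^2-n)+O(s_n-s_1)$. This cannot be negative for all $t$ near $t_1$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{secmain}

\subsection{States of moderate dissipation}
In this subsection the time $t\le T$ is frozen. For a state with $Lv\in L^2$ we put
$$f:=F-\sigma,\qquad D:=\|f\|^2/\ep .$$
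Along a solution $f=-\ep\,\partial_tv_\ep$, so $D$ is the dissipation rate. Given a constant $M_1$, we call a state \emph{slow} if
$$|P|+[v]^2\le M_1\Lambda\qquad\text{and}\qquad D\le1/\ep .$$
A slow state has boundedly many cores, each of width $\ep$.

\begin{prop}\label{structure}
Every slow state satisfies
\begin{equation}\label{H1}
|P|+\ep\|Lv\|^2+\ep\int_{\Gamma\setminus\J_{C\ep}}|v'|^2\le C .
\end{equation}
There are a set $Y\supset\J$ of at most $C$ points on the lines, and an integer-valued step function $\vs$, with
$$(\vs)'=\sum_{i=1}^n\zeta_i\delta_{x_i},\qquad n\le C,\quad\zeta_i=\pm1,\quad x_i\in Y\ \text{(repetitions allowed)}.$$
There is also a function $v^*$, obtained from $\vs$ by replacing each jump with an affine transition of length comparable to $\ep$. Outside $Y_{C\ep}$, both $\vs$ and $v^*$ equal the integer nearest to $v$, and
\begin{equation}\label{approx}
\|v-\vs\|^2+\|v-v^*\|^2\lesssim\ep,\qquad P(\Gamma\setminus Y_r)\lesssim\ep/r\quad\text{for }\ep\le r\le1 .
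\end{equation}
\end{prop}

The proof is given in the Appendix. We add to $Y$ a fixed point $o\in\Gamma$, and we write $B_i:=\zeta_ib_k$ if $x_i\in\Gamma_k$. Since $\vs=\vb$ near infinity, $|\vs|\le C$. By Lemma \ref{osc}(a), $\omega(r)\le C$ for $r\ge\ep$.

Let $\xi$ be $r$-admissible, with $r\ge\ep$ and $|\xi|\lesssim r$. Take $g=v^*$ in \eqref{pohoeq}. By \eqref{kappa}, $\kappa$ is $(C/r)$-Lipschitz and $\|\partial_y\kappa(x,\cdot)\|\lesssim r^{-1/2}$. We integrate by parts in $\la\sigma,\xi v'\ra$ and use \eqref{approx}. This gives
\begin{equation}\label{atomic}
\int\xi'\,dP=\frac12\sum_{i,j}\zeta_i\zeta_j\kappa(x_i,x_j)-\sum_i\zeta_i(\sigma\xi)(x_i)-\la f,\xi v'\ra+O\big(\sqrt{\ep/r}\big).
\end{equation}
Moreover, Lemma \ref{osc}(d) gives
\begin{equation}\label{fterm}
|\la f,\xi v'\ra|\lesssim\sqrt{\ep D}\;r\ep^{-1/2}=r\sqrt D .
\end{equation}

For $\chi\in C_c^\infty(\R^2)$ and $w=v-\vb$ we define the localized energy
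$$E^\chi(v):=\tfrac12a(w,\chi w)+\int\chi\,dP .$$

\begin{prop}\label{quant}
There is a finite set $\mathcal Q\ni0$, independent of $\ep$, such that every slow state satisfies
\begin{gather}
\dist(|P|,\mathcal Q)\lesssim1/\Lambda,\qquad\big|E_\ep(v)-\Lambda|P|\big|\lesssim\log(2+D+\|w\|),\label{q1}\\
\Big|E^\chi(v)-\Lambda\int\chi\,dP\Big|\le C_\chi\log(2+D).\label{q2}
\end{gather}
\end{prop}

\begin{proof}
For $\chi\in C_c^\infty(\R^2)$ or $\chi\equiv1$, put
$$q_\chi(r):=\frac12\sum_{|x_i-x_j|\le r}\chi(x_j)\,B_i\cdot AB_j,\qquad
\eta(r):=\sum_{z\ne z'\in Y}\min\Big\{\frac{|z-z'|}r,\frac r{|z-z'|}\Big\}.$$
Then $\int_0^\infty\eta(r)\frac{dr}r\le C$, and $q_1$ takes its values in a fixed finite set $\mathcal Q$. We claim that, for $\ep\le r\le1$,
\begin{equation}\label{scale}
\Big|q_\chi(r)-\int\chi\,dP\Big|\le C_\chi\Big(\eta(r)+\sqrt{\ep/r}+\min\{1,r\sqrt{1+D}\}\Big).
\end{equation}
We may assume that $r$ and $\eta=\eta(r)$ are below a small constant. Then $Y$ splits into clusters of diameter at most $\eta r$, at mutual distance at least $r/\eta$. In each cluster choose a point $z$, taking the crossing if there is one. Since $\J\subset Y$, every line that meets $B_{2r}(z)$ passes through $z$. So the field $X(x)=(x-z)\psi(|x-z|/r)$ is tangent and $r$-admissible, where $\psi$ is a cutoff equal to $1$ on $[0,1]$ and to $0$ beyond $2$.

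If $x_i$ and $x_j$ both lie in the cluster, then $\zeta_i\zeta_j\kappa(x_i,x_j)=B_i\cdot AB_j$. Otherwise $\kappa(x_i,x_j)=O(\eta)$. Hence, by \eqref{approx}--\eqref{fterm},
$$P(B_r(z))=\tfrac12Q\Big(\sum_{x_i\in B_r(z)}B_i\Big)+O\Big(\eta+\sqrt{\ep/r}+r\sqrt{1+D}\Big).$$
We multiply by $\chi(z)$, sum over the clusters and use \eqref{approx}. This proves \eqref{scale}.

Some $r\in[\ep^{3/4},\ep^{2/3}]$ has $\eta(r)\lesssim1/\Lambda$. This choice gives the first bound in \eqref{q1}. Integrating \eqref{scale}, we also find
\begin{equation}\label{intq}
\int_\ep^1q_\chi(r)\frac{dr}r=\Lambda\int\chi\,dP+O(\log(2+D)).
\end{equation}
By \eqref{Eel}, \eqref{H1} and \eqref{approx}, $E_\ep(v)=E_{el}(v^*)+O(1)$. Therefore
\begin{equation}\label{Eexp}
\begin{split}
E_\ep(v)&=-\frac12\sum_{i,j}B_i\cdot AB_j\,\log\max\{\ep,|x_i-x_j|\}+O(1)\\
&=\int_\ep^1q_1(r)\frac{dr}r+\int_1^\infty\big(q_1(r)-q_1(\infty)\big)\frac{dr}r+O(1).
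\end{split}
\end{equation}
Suppose that $r\ge C(1+\|w\|^2)$ and that $\eta(r)$ is small. Consider a cluster that does not contain $o$. On each line, $\vs$ is constant on the two intervals of length $r$ adjacent to the jumps in this cluster, and $\vb$ is one and the same integer on both. Since $\|\vs-\vb\|^2<r$, we have $\vs=\vb$ on both intervals. So the cluster has zero total Burgers vector, and $q_1(r)=q_1(\infty)$. The last integral in \eqref{Eexp} is thus $O(\log(2+\|w\|))$, and \eqref{q1} follows.

Finally, let $w^*=v^*-\vb$. As above,
$$a(w,\chi w)=\iint K(x,y)\,(w^*)'(x)\,(\chi w^*)'(y)+O(1).$$
For $x$ outside a fixed large ball, the integral in $y$ is bounded, as one sees by integrating by parts. For $x$ inside the ball we may replace $(\chi w^*)'$ by $\chi\,(v^*)'$, $(w^*)'$ by $(v^*)'$, and $K$ by $-b_k\cdot Ab_l\log\min\{1,|x-y|\}$, each time with a bounded error. Hence $E^\chi(v)=\int_\ep^1q_\chi(r)\frac{dr}r+O(1)$, and \eqref{intq} gives \eqref{q2}.
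\end{proof}

The first line of \eqref{Eexp} also holds, with the same proof, for any fixed superposition of layers.

\begin{prop}\label{limit}
Let $v_\ep$ be slow states with $D$ bounded, converging to $v$ in $L^1_{loc}$ along a sequence $\ep\to0$. Then $v$ is an integer-valued step function, and the following hold.

\emph{(a)} $P_\ep\to\nu[v]$ vaguely in $\R^2$, and every jump of $v$ outside $\J$ equals $\pm1$.

\emph{(b)} Let $I\subset\Gamma_k\setminus\J$ be a compact interval containing exactly one jump $\zeta$ of $v$, in its interior. Along a subsequence there are $y_\ep\in I$ such that $v_\ep(y_\ep+\ep\,\cdot)$ converges locally uniformly to $m+u_k(\zeta\,\cdot)$, with $m\in\Z$, and
\begin{equation}\label{tight}
\lim_{R\to\infty}\limsup_{\ep\to0}P_\ep\big(I\setminus[y_\ep-R\ep,y_\ep+R\ep]\big)=0 .
\end{equation}

\emph{(c)} If, in addition, $\xi\in C_c^\infty(I)$ equals $1$ near the jump, then $\zeta\ep^{-1}\la f,\xi\Psi'(v_\ep)\ra$ converges to the force $\mathcal F$ in \eqref{ODE}.
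\end{prop}

\begin{proof}
We pass freely to subsequences. The points of $Y$ converge or go to infinity, and $v=\lim\vs_\ep$. Let $r=r_\ep\to0$ so slowly that $\ep/r\to0$, that $\eta(r)\to0$, and that $|x_i-x_j|\le r$ exactly when $|x_i-x_j|\to0$. Then \eqref{scale} gives $P_\ep\to\nu[v]$.

Group the points of $Y$ into \emph{cores}, two points being in the same core if their distance is $O(\ep)$. Consider a core that converges to $z\in\Gamma_k\setminus\J$, and let $y_\ep$ be one of its points. By \eqref{H1}, $V_\ep:=v_\ep(y_\ep+\ep\,\cdot)$ converges locally uniformly to some $V$ with $V'\in L^2$ and $W(V)\in L^1$. Let $\xi$ be a fixed cutoff equal to $1$ near $z$, and let $\xi_\ep=\xi(y_\ep+\ep\,\cdot)$. Lemma \ref{osc}(d) with $r=1$ gives
\begin{equation}\label{blow}
\|\pi Q_kH(\xi_\ep V_\ep')+\xi_\ep W'(V_\ep)\|_{L^2(\R)}\lesssim\sqrt\ep .
\end{equation}
By Lemma \ref{class}, $V$ is an integer constant or a layer. In the first case $\vs$ has zero net jump in the core, and $P_\ep$ has vanishing mass within distance $R\ep$ of the core, for each $R$. In the second case the net jump is $\pm1$.

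Suppose that at least two layers converge to $z$. Let $r$ be the least distance between two of them, so that $\ep\ll r\ll1$. We rescale by $r$ around one of these two. The layers that stay at bounded distance converge to at least two distinct points $s_i$, with signs $\hat\zeta_i$. We use \eqref{atomic} with $\xi=r\psi$, where $\psi$ is a cutoff in the rescaled variable, equal to $1$ near $s_i$ and to $0$ near the other $s_j$. The left-hand side tends to zero by \eqref{approx}. By \eqref{kappa} and \eqref{fterm}, the right-hand side tends to $Q_k\sum_{j\ne i}\hat\zeta_i\hat\zeta_j/(s_i-s_j)$. This contradicts Lemma \ref{particles}(a). So at most one layer converges to $z$. Together with \eqref{approx}, this proves (a) and (b).

By \eqref{sqrtW} and \eqref{tight}, $\xi_\ep W'(V_\ep)\to W'(V)$ and $\xi_\ep\Psi'(V_\ep)\to\Psi'(V)=\zeta V'$ in $L^2(\R)$. By \eqref{blow}, also $\xi_\ep V_\ep'\to V'$ in $L^2(\R)$. Hence
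$$\|\xi(v_\ep'-\zeta\ep^{-1}\Psi'(v_\ep))\|=o(\ep^{-1/2}),\qquad\text{while}\qquad\|f\|\lesssim\ep^{1/2}.$$
It remains to find the limit of $\la f,\xi v_\ep'\ra$. In \eqref{atomic} the left-hand side tends to zero by (a), and the two sums together converge to $\mathcal F$. This proves (c).
\end{proof}

\subsection{The dissipation estimate and compactness}
We now consider a solution on $[0,T]$, and put
$$w:=v_\ep-\vb,\qquad J(t):=\int_0^tD,\qquad\ell(t):=\int_0^t\sqrt{|P|D}.$$
By \eqref{sqrtW},
\begin{equation}\label{Phit}
\|\partial_t\Phi(v_\ep)\|_{L^1}+\|\partial_t\Psi(v_\ep)\|_{L^1}\lesssim\sqrt{|P|D},\qquad\|v_\ep-\Phi(v_\ep)\|^2\lesssim\ep|P| .
\end{equation}
An integration by parts in time gives
\begin{equation}\label{work}
\mathcal W_\ep(t)=\la\sigma(t),v_\ep(t)-v^0_\ep\ra-\int_0^t\la\partial_t\sigma,v_\ep-v_\ep^0\ra .
\end{equation}
Since $\Phi-\mathrm{id}$ is bounded, it follows that $|\mathcal W_\ep(t)|\lesssim1+\ell(t)$. Also, $\|w(t)\|\le M+\sqrt{TJ(t)/\ep}$. So \eqref{enid}, Lemma \ref{form}(c) and Young's inequality give
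$$|P|(t)+c[v_\ep(t)]^2+J(t)\le C\Lambda+\tfrac12J(t)+C\int_0^t|P| .$$
By Gronwall's lemma,
\begin{equation}\label{apriori}
|P|+[v_\ep]^2+J+|E_\ep(v_\ep)|\lesssim\Lambda\qquad\text{on }[0,T].
\end{equation}
Hence $v_\ep(t)$ is slow whenever $D(t)\le1/\ep$. The remaining times have measure $O(\ep\Lambda)$, and at those times $\Lambda\le\log D$. In particular $|P|\lesssim\log(2+D)$ for almost every $t$, and so
\begin{equation}\label{PD}
\sqrt{|P|D}\lesssim(1+D)^{2/3}.
\end{equation}

Write $\ell=\ell(T)$. At a slow time the function $\vs-\vb$ is bounded. By \eqref{data}, \eqref{approx} and \eqref{Phit}, it is the sum of a function bounded in $L^2$ and of $\Phi(v_\ep(t))-\Phi(v_\ep^0)$, whose $L^1$ norm is $O(\ell)$. Therefore
\begin{equation}\label{wbound}
\|w(t)\|^2\lesssim1+\ell\qquad\text{at slow times.}
\end{equation}
Let $\tilde E(t):=E_\ep(v_\ep^0)-J(t)$. For almost every $t$ we have
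$$\dist(\tilde E(t),\Lambda\mathcal Q)\lesssim\log(2+D(t))+\ell .$$
This follows from \eqref{enid} and \eqref{q1} at slow times, and from \eqref{apriori} at the others. So, for $\lambda\ge2$, the values of $\tilde E$ on $\{D\le\lambda\}$ lie in a set of measure $O(\log\lambda+\ell)$. Since $\tilde E$ is monotone and $\tilde E'=-D$, we obtain
$$\int_{\{D\le\lambda\}}D\,dt\lesssim\log\lambda+\ell .$$
We split $\{D>\lambda\}$ into the sets $\{2^j\lambda<D\le2^{j+1}\lambda\}$ and find, for $\theta\in(0,1)$,
$$\int_0^TD^\theta\le T\lambda^\theta+C_\theta\lambda^{\theta-1}(\log\lambda+\ell).$$
Take $\theta=2/3$ and let $\lambda$ be a large constant. In view of \eqref{PD}, the term containing $\ell$ can be absorbed, and we get $\ell\le C$. The same inequality then proves \eqref{Dtheta}.

It follows that $(1+D)^{2/3}$ is bounded in $L^{4/3}(0,T)$. By \eqref{Phit} and \eqref{PD}, the maps $t\mapsto\Phi(v_\ep(t))$ are equicontinuous for the $L^1$ distance. At slow times they are close to step functions of bounded size and variation, and these form a compact subset of $L^1_{loc}$. By the Arzel\`a--Ascoli argument and a diagonal procedure, a subsequence of $v_\ep$ converges to some $v$ in $C([0,T];L^1_{loc})$ for all $T$. Each $v(t)$ is an integer-valued step function, with total variation at most $C_T$ for $t\le T$.

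By Fatou's lemma, $\liminf D(t)<\infty$ for almost every $t$. At such times the jumps of $v(t)$ outside $\J$ equal $\pm1$, by Proposition \ref{limit}. Moreover, $|\{D>\lambda\}|\lesssim\lambda^{-1/2}$ uniformly in $\ep$. So the convergences in Proposition \ref{limit}(a) and (c) hold in measure with respect to $t$. By \eqref{q2},
\begin{equation}\label{inmeasure}
\Lambda^{-1}E^\chi(v_\ep(t))\to\int\chi\,d\nu[v(t)]\qquad\text{in measure.}
\end{equation}
Finally, \eqref{enid}, \eqref{q1} and \eqref{wbound} give
\begin{equation}\label{mass}
|P|(t)\le\Lambda^{-1}E_\ep(v_\ep^0)+o(1)\qquad\text{whenever $D(t)$ stays bounded.}
\end{equation}

\subsection{Frank's rule}
The next lemma shows that the energy released at one place cannot be used at another.

\begin{lem}\label{local}
Let $\chi\in C_c^\infty(\R^2)$ be constant near each crossing. For $0\le t_1<t_2\le T$,
$$\Big|E^\chi(v_\ep(t_2))-E^\chi(v_\ep(t_1))+\int_{t_1}^{t_2}\!\!\int_\Gamma\ep\chi|\partial_tv_\ep|^2\Big|\le C_\chi\Lambda\int_{t_1}^{t_2}(1+D)^{2/3}+C_\chi\sqrt\Lambda .$$
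\end{lem}

\begin{proof}
The commutator $\mathcal Ch:=L(\chi h)-\chi Lh$ is bounded on $L^2$ and on $H^{1/2}$. Within one line this follows by Fourier transform, since $\big||\vartheta|-|\vartheta'|\big|\le|\vartheta-\vartheta'|$. Between two lines, its kernel $(\chi(y)-\chi(x))\partial_x\partial_yK$ is smooth, and it is $O((1+|x-y|)^{-2})$ together with its derivatives. By \eqref{PN},
$$\frac d{dt}E^\chi(v_\ep)+\int_\Gamma\ep\chi|\partial_tw|^2=\la\chi(\sigma-L\vb),\partial_tw\ra+\tfrac12\la\mathcal Cw,\partial_tw\ra .$$
Write $w=w_1+w_2$, with $w_1=\Phi(v_\ep)-\vb$. We apply the inequality $\|h\|^2\lesssim\|h\|_{L^1}^2+[h]^2$ to $w_1(t)-w_1(0)$. With \eqref{Phit} and \eqref{apriori}, it gives $\|w_1\|_{H^{1/2}}+\|w\|\lesssim\sqrt\Lambda$ at all times. After an integration by parts in time, the first term on the right therefore contributes $O(\sqrt\Lambda)$. Next,
$$\la\mathcal Cw,\partial_tw\ra=\la\mathcal Cw_2,\partial_tw\ra-\la\mathcal C\partial_tw_1,w_2\ra+\frac d{dt}\la\mathcal Cw_1,w_2\ra+\la\mathcal Cw_1,\partial_tw_1\ra .$$
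By \eqref{Phit}, the first two terms are $O(\sqrt{|P|D})$, and $\la\mathcal Cw_1,w_2\ra=O(\sqrt\ep\,\Lambda)$. In the last term we split $\mathcal Cw_1$ at frequency $1/\ep$. The low part is bounded in $L^\infty$ by $C\sqrt\Lambda\,\|w_1\|_{H^{1/2}}\lesssim\Lambda$. The high part is $O(\sqrt{\ep\Lambda})$ in $L^2$. So this term is $O(\Lambda\sqrt{|P|D}+\sqrt{\Lambda D})$. We conclude by \eqref{PD}.
\end{proof}

Take a countable dense family of nonnegative $\chi$ as in the lemma. Along a further subsequence, \eqref{inmeasure} holds almost everywhere and $(1+D)^{2/3}$ has a weak limit $\Theta\in L^{4/3}$. Then, outside a null set of times,
$$t\mapsto\int\chi\,d\nu[v(t)]-C_\chi\int_0^t\Theta$$
is nonincreasing. Hence the vague limits $\nu(t\pm)$ exist, they equal $\nu[v(t)]$ for almost every $t$, and $\nu(t+)\le\nu(t-)$.

These limits consist of boundedly many atoms, whose masses lie in a finite set. So a strict decrease of an atom is at least a fixed positive amount. Call $(t,z)$ a \emph{drop} if $\nu(t+)(\{z\})<\nu(t-)(\{z\})$. It follows that there are finitely many drops with $t\le T$ and $z$ in a given bounded set.

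\subsection{Motion and collisions}
For $z\in\Gamma_k\setminus\J$, let $n_\pm(t,z):=2\nu(t\pm)(\{z\})/Q_k$. At almost all times slightly after $t$ there are exactly $n_+$ free dislocations near $z$, and slightly before $t$ there are exactly $n_-$.

Call $(t,z)$ \emph{regular} if $n_-=n_+\le1$. Since $v$ is continuous in $L^1_{loc}$, near a regular point it has either no jump, or exactly one jump $\zeta=\pm1$ at a continuous position $s(t)$. In the second case take $\xi$ as in Proposition \ref{limit}(c). Since $f=-\ep\,\partial_tv_\ep$,
$$-\zeta\frac d{dt}\int\xi\,\Psi(v_\ep)\to\mathcal F(t)\qquad\text{in measure.}$$
The left-hand side is bounded in $L^{4/3}$, by \eqref{Phit}, so the convergence holds in $L^1$. On the other hand, $\int\xi\Psi(v_\ep)$ converges to $\gamma_k^{-1}\int\xi v=-\zeta\gamma_k^{-1}s(t)+\mathrm{const}$. As $\mathcal F$ is continuous, $s$ is of class $C^1$ and solves \eqref{ODE}.

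We claim that $n_-=n_+=n\ge2$ never occurs. Otherwise, take such a point $(t_0,z)$ with the least possible $n$. There are no drops near it. So, locally, $\nu(t\pm)=\frac12Q_k\sum_{i=1}^n\delta_{s_i(t)}$, with continuous $s_1\le\dots\le s_n$. By the minimality of $n$, at each time the $s_i$ are either all distinct or all equal. They are distinct at almost every time, and while they are distinct they solve a system as in Lemma \ref{particles}. Their net jump $m$ is constant, by continuity in $L^1_{loc}$. One interval of distinct positions ends in a total collapse at a time not later than $t_0$, so $|m|\le1$. Another begins with a total collapse at a time not earlier than $t_0$, so $m^2\ge n$. This is a contradiction.

Thus every point $(t,z)$ with $t>0$ and $z\notin\J$ is either regular or an isolated drop. Just before and just after a drop, the dislocations near $z$ are distinct and solve \eqref{ODE}. By Lemma \ref{particles}(b), the incoming ones alternate, so the jump $m$ of $v(t)$ at $z$ satisfies $|m|\le1$. By Lemma \ref{particles}(c), $n_+\le1$, and hence $n_+=|m|$. This last step also applies at $t=0$, if $|m|\le1$.

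It remains to exclude that dislocations arrive from infinity. By \eqref{Phit} and the bound on $\ell$, the measure $|\partial_tv|$ has mass at most $C$ on $(0,T)\times\Gamma$. So the trajectories have total length at most $C$. Follow a free dislocation backwards in time, choosing any incoming branch at each collision. The path has finite length, and since $n_-\ge n_+$ it can only end at a crossing or at a jump of $v(0)$. Therefore all the jumps stay in a fixed ball for $t\le T$.

Consequently there are finitely many drops up to time $T$, and the total mass of $\nu$ is piecewise constant and nonincreasing. Its bound follows from \eqref{mass}. By \eqref{wbound}, $v(t)-\vb\in L^2$, so $v(t)=\vb$ near infinity. The proof of Theorem \ref{main} is complete.\qed

\section{Proof of Theorems \ref{parallel} and \ref{lock}}\label{seclock}

\subsection{Proof of Theorem \ref{parallel}}
Let $v$ be any limit given by Theorem \ref{main}. By (ii), exactly one dislocation leaves each initial jump, and there are no others. By (i), these dislocations follow the unique solution of \eqref{ODE} up to its first collision. By (ii), each colliding group is then replaced by its net jump, which is $0$ or $\pm1$. The number of dislocations has decreased, so finitely many such steps determine $v$ for all times. Since the limit is unique, the whole family converges.\qed

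\subsection{Proof of Theorem \ref{lock}}
Let $B_k=\zeta_kb_k$. By \eqref{indep} and the Cauchy--Schwarz inequality, $\mu<Q_1$. By \eqref{Eexp}, $E_\ep(v_\ep^0)=Q_1\Lambda+O(1)$.

Let $v$ be any limit. Suppose that $v(t)$ has $n$ free dislocations and Burgers vector $B$ at the origin. By Theorem \ref{main}(iii), $nQ_1+Q(B)\le2Q_1$ for almost every $t$. The net jump on $\Gamma_k$ is $\zeta_k$. If $n=2$, then $B=0$ and there is one dislocation on each line. If $n=1$, with the free dislocation on $\Gamma_1$, say, then $B=B_2$ or $B=2B_1+B_2$. The second case is excluded, because $Q(2B_1+B_2)=5Q_1-4\mu>Q_1$. If $n=0$, then $v(t)=v_{lock}$.

By continuity, at all times $v(t)$ has exactly one jump on each line, at a continuous position $x_k=s_k(t)e_k$. The total mass of $\nu[v(t)]$ is $Q_1-\mu$ if $v(t)=v_{lock}$, and $Q_1$ otherwise.

Let $S:=s_1^2/\gamma_1+s_2^2/\gamma_2$. On $\{S>0\}$ the forces $\mathcal F_k$ are continuous, and $\dot s_k=\gamma_k\mathcal F_k$ wherever $s_k\ne0$. So $s_k$ is locally Lipschitz on $\{S>0\}$, and the formula $\frac d{dt}s_k^2=2\gamma_ks_k\mathcal F_k$ holds there also when $s_k=0$. Therefore, on $\{S>0\}$,
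$$\dot S=-2B_1\cdot\big((x_1-x_2)\cdot\nabla\big)G(x_1-x_2)B_2=2B_1\cdot AB_2=-2\mu .$$
Hence $S(t)=2\mu(T_c-t)^+$, and $v(t)=v_{lock}$ exactly when $t\ge T_c$. If a stress is switched on later, the total mass of $\nu$ cannot return to $Q_1$. So the limit stays equal to $v_{lock}$.

We now prove \eqref{forever}. Apply Lemma \ref{local} and \eqref{inmeasure} on short time intervals around $T_c$, with $0\le\chi\le1$ and $\chi=1$ near the origin. They show that the energy dissipated there is at least $(\mu-o(1))\Lambda$. Since $\sigma\equiv0$, it follows that
\begin{equation}\label{low}
\sup_{t\ge T_c+1}E_\ep(v_\ep(t))\le(Q_1-\mu+o(1))\Lambda .
\end{equation}
Let $t_\ep\ge T_c+1$ be any times at which $\|v_\ep(t_\ep)-\vb\|$ is bounded. Theorem \ref{main} applies to $v_\ep(t_\ep+\cdot)$. By \eqref{low} and the list of configurations above, its only possible limit is $v_{lock}$. Hence
\begin{equation}\label{shift}
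v_\ep(t_\ep+\cdot)\to v_{lock}\qquad\text{in }C([0,2];L^1_{loc}).
\end{equation}
By \eqref{Dtheta} we can choose $t'_\ep\in[t_\ep+1,t_\ep+2]$ with $D(t_\ep')$ bounded. At these times, \eqref{mass} and Proposition \ref{limit}(a) give $P(\{|x|>1\})\to0$. By \eqref{H1}, $\dist(v_\ep,\Z)\to0$ uniformly for $|x|>2$. Together with \eqref{approx}, this yields $\|v_\ep(t'_\ep)-v_{lock}\|\to0$.

Since the sequence $t_\ep$ was arbitrary, the following holds for small $\ep$. Every time $t\ge T_c+1$ with $\|v_\ep(t)-v_{lock}\|\le1$ is followed by another such time in $[t+1,t+2]$. We obtain a first such time, not later than $T_c+4$, by starting from a slow time in $[T_c+1,T_c+2]$ and using \eqref{wbound}. Then \eqref{shift} gives \eqref{forever}.\qed

\section{Proof of Theorem \ref{barrier}}\label{secbarrier}

Let $U^y$ be equal to $u_k((s-y)/\ep)$ on $\Gamma_k$ and to $0$ on the other lines. By \eqref{layer}, the derivative of $E_\ep(U^y)$ in $y$ vanishes. So $e_\ep:=E_\ep(U^y)$ does not depend on $y$. By \eqref{Eexp}, $e_\ep=\frac12Q_k\Lambda+O(1)$.

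Let $v$ be a limit. For almost every $t$, the mass of $\nu[v(t)]$ is at most $\frac12Q_k$. Since $Q_k$ is minimal, either $v(t)$ has a single jump, which lies on $\Gamma_k$, or all its jumps are at crossings. There are finitely many configurations of the second kind. By continuity, $v(t)$ always has a single jump, at a continuous position $s(t)$ on $\Gamma_k$.

We place the origin at $p$, and measure $s$ from $p$ on $\Gamma_k$ and $\Gamma_l$. Suppose by contradiction that the dislocation passes through $p$, say from left to right. Then there are $t_1<t_2$ and an arbitrarily small $\varrho>0$ with
$$s(t_1)=-\varrho,\qquad s(t_2)=\varrho,\qquad|s|\le\varrho\ \text{ on }[t_1,t_2].$$

\noindent\emph{Step 1: no energy is lost in the passage.}
Let $O:=\{t\in[t_1,t_2]:s(t)\ne0\}$. Take times in a compact subset of $O$ at which $D$ is bounded. By \eqref{mass} and Proposition \ref{limit}, asymptotically all of $P$ is carried by one layer, centered at some $y$.

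We have $[v_\ep-v^*]^2\lesssim\la Lv_\ep-Lv^*,v_\ep-v^*\ra\le C$. So at every other core, including those at the crossings, the rescaled functions are bounded in $H^{1/2}_{loc}$ on each line. Their limits in $L^2_{loc}$ are integer-valued $H^{1/2}_{loc}$ functions, hence constants. The region outside $Y_{R\ep}$ contributes $O(\ep/R)$ to $\|v_\ep-\vs\|^2$, by \eqref{approx}. We conclude that
\begin{equation}\label{near}
\|v_\ep-U^y\|^2=o(\ep)\qquad\text{and, by \eqref{Eel},}\qquad E_\ep(v_\ep)=e_\ep+o(1).
\end{equation}

By \eqref{work}, $\mathcal W_\ep$ converges uniformly to a continuous function $\mathcal W$, which is constant on every interval where $v$ is constant. By \eqref{enid} and \eqref{near}, the monotone functions $J$ converge to $\mathcal W$ in measure on $O$. Since $\mathcal W$ is constant on each component of $[t_1,t_2]\setminus O$, monotonicity gives $J\to\mathcal W$ locally uniformly in $(t_1,t_2)$. Therefore, locally uniformly in $(t_1,t_2)$,
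\begin{equation}\label{noloss}
E_\ep(v_\ep(t))-e_\ep\to0\qquad\text{and}\qquad\int_t^{t+\ep^2}D\to0 .
\end{equation}

\noindent\emph{Step 2: convexity near a layer.}
We claim that there are $c,\delta,R_0>0$ with the following property. Let $R_0\ep\le|y|\le3\varrho$, $\la h,\partial_sU^y\ra=0$ and $\|h\|^2\le\delta^2\ep$. Then the state $U^y+h$ satisfies
\begin{equation}\label{convex}
c\,\|h\|^2/\ep\le e_\ep-E_\ep(U^y+h)+\|F\|\,\|h\| .
\end{equation}
The operator $\pi Q_k(-\Delta)^{1/2}+W''(u_k)$ has essential spectrum $[W''(0),\infty)$, and the positive function $u_k'$ lies in its kernel. So zero is its lowest eigenvalue and is simple, and the operator is strictly positive on the orthogonal complement of $u_k'$.

Take a partition $\chi_1^2+\chi_2^2=1$ at a scale comparable to $R_0\ep$, with $\chi_1=1$ near the center of the layer and $\chi_1=0$ on the other lines. We use the spectral gap for $\chi_1h$, which is almost orthogonal to $\partial_sU^y$. For $\chi_2h$ we use $a\ge0$ and $W''(U^y)\ge c$. By Lemma \ref{form}(b), the localization error is $O(\|h\|^2/(R_0\ep))$. For large $R_0$ we obtain
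$$a(h,h)+\ep^{-1}\int W''(U^y)h^2\ge c\,\|h\|^2/\ep .$$
Since $W''$ is bounded, the left-hand side also controls $a(h,h)$. By the Gagliardo--Nirenberg inequality,
$$\ep^{-1}\int|h|^3\lesssim\ep^{-1}\|h\|^2\|h\|_{H^{1/2}}\lesssim\delta\,\big(a(h,h)+\|h\|^2/\ep\big).$$
So, for small $\delta$, the second derivative of $\theta\mapsto E_\ep(U^y+\theta h)$ is at least $c\|h\|^2/\ep$ on $[0,1]$. A Taylor expansion at $\theta=1$ gives \eqref{convex}. We also take $2\delta<\|u_k(\cdot-1)-u_k\|_{L^2(\R)}$.
\medskip

\noindent\emph{Step 3: conclusion.}
Fix $R\ge R_0+1$ and put
$$d(t):=\ep^{-1/2}\min\big\{\|v_\ep(t)-U^y\|:\ -2\varrho\le y\le-R\ep\big\}.$$
By \eqref{near}, $d=o(1)$ at some time shortly after $t_1$. Near $t_2$ we have $d\to\infty$. So $d=\delta/2$ at some time in a fixed compact subset of $(t_1,t_2)$. By \eqref{noloss}, during the following time interval of length $\ep^2$ the solution moves by $o(\sqrt\ep)$ in $L^2$. That interval contains a time $t_\ep$ at which
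$$d(t_\ep)\to\delta/2,\qquad\|F\|=o(\ep^{-1/2}),\qquad E_\ep(v_\ep)-e_\ep\to0 .$$
Let $y$ minimize $\|v_\ep(t_\ep)-U^y\|$ over all of $\R$, and let $h:=v_\ep(t_\ep)-U^y$. Then $\la h,\partial_sU^y\ra=0$. By the choice of $\delta$, the point $y$ is within $\ep$ of $[-2\varrho,-R\ep]$. So \eqref{convex} gives $\|h\|=o(\sqrt\ep)$. As $d(t_\ep)\to\delta/2$, we must have $y\notin[-2\varrho,-R\ep]$. The case $y<-2\varrho$ is impossible, because $s\ge-\varrho$. Hence, along a subsequence, $y/\ep\to-R'$ with $R-1\le R'\le R$.

On $\Gamma_l$ we have $LU^y=F-\ep^{-1}W'(h)-Lh$. We test this identity with $\varphi(\cdot/\ep)$, where $\varphi\in C_c^\infty(\R\setminus\{0\})$. The three terms on the right tend to zero. With $g:=b_l\cdot Gb_k$, we obtain by homogeneity
$$\int_\R\partial_{e_l}g\big(se_l+(1-\tau/R')e_k\big)\,u_k'(\tau)\,d\tau=0\qquad\text{for all }s\ne0 .$$
We let $R\to\infty$ and find that $g$ is constant on the line $e_k+\R e_l$. At infinity $g=-b_l\cdot Ab_k\log|x|+O(1)$, so $b_l\cdot Ab_k=0$. Then $g$ is even and $0$-homogeneous, and therefore constant. This contradicts our assumption.\qed

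\section*{Appendix. Proof of Proposition \ref{structure}}
\setcounter{equation}{0}\setcounter{thm}{0}
\renewcommand{\theequation}{A.\arabic{equation}}\renewcommand{\thethm}{A.\arabic{thm}}

Let $v$ be slow, so that $\|F\|\le C$. By \eqref{sqrtW}, if $|\xi|\le1$ then
\begin{equation}\label{Lv}
\ep\|\xi Lv\|^2\lesssim\int\xi^2dP+\ep .
\end{equation}
By Lemma \ref{osc}(a), $\omega^2\lesssim\Lambda$ at all scales, and there is a scale
\begin{equation}\label{good}
R\in[\ep^{3/4},\ep^{2/3}]\qquad\text{with}\qquad\omega(R)\le C .
\end{equation}
We call a point $x\notin\J$ \emph{bad} if $\dist(v(x),\Z)>\delta_0$. The following lemma will be used twice.

\begin{lem}\label{step}
Let $\ep\le\rho\le\frac18$. Let $Y\supset\J$ have at most $N$ points, and suppose that $Y_\rho$ contains all the bad points. Put $\Omega:=1+\omega(\rho)$. Then there is an integer-valued step function $\vs$ with jumps in $Y_{2\rho}$. There is also a function $v^*$, obtained from $\vs$ through affine transitions of length comparable to $\rho$. Both equal the integer nearest to $v$ outside $Y_{2\rho}$. With constants depending on $N$, and for $8\rho\le r\le1$,
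$$\int|(\vs)'|\lesssim\Omega,\qquad\|v-\vs\|^2+\|v-v^*\|^2+rP(\Gamma\setminus Y_r)\lesssim\ep|P|+\rho\,\Omega^2 .$$
\end{lem}

\begin{proof}
The integer nearest to $v$ is locally constant outside $Y_\rho$. On each line, consider the components $I$ of $Y_{2\rho}$ that meet $Y_\rho$. They have length at most $4N\rho$, and their two end segments of length $\rho$ lie outside $Y_\rho$. By Lemma \ref{osc}(b), the nearest integers on these segments differ from $c_I$ by $O(\Omega)$. Let $\vs$ jump from one integer to the other at the midpoint of $I$, and let $v^*$ be affine on $I$. Elsewhere let both functions be the nearest integer. Lemma \ref{osc}(b) then gives all the bounds except the one on $P$.

Let $h=v-v^*$. Let $\chi$ be a $(2/r)$-Lipschitz cutoff that vanishes on $Y_{r/2}$ and equals $1$ outside $Y_r$. On its support, $W'(v)h\ge ch^2$ and $|Lv^*|\lesssim\Omega/\dist(\cdot,Y)$. We test $F=Lv^*+Lh+\ep^{-1}W'(v)$ with $\chi^2h$. By Lemma \ref{form}(b),
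$$\ep^{-1}\|\chi h\|^2\lesssim\big(1+\Omega r^{-1/2}\big)\|\chi h\|+\|h\|^2/r .$$
Since $P(\Gamma\setminus Y_r)\lesssim\ep^{-1}\|\chi h\|^2$, Young's inequality concludes the proof.
\end{proof}

\noindent\emph{Step 1: the mass $|P|$ is bounded.}
Let $\rho=\ep^{4/5}$. Let $x$ be a bad point at distance at least $\rho$ from $\J$. Let $I$ and $I'$ be the intervals centered at $x$ with radii $\rho$ and $\rho/2$. By Lemma \ref{osc}(d) and \eqref{Lv}, $\ep\int_{I'}|v'|^2\lesssim P(I)+\ep\Lambda/\rho$. Hence
$$c\le W(v(x))\le\frac1\rho\int_{I'}W(v)+\int_{I'}|W'(v)v'|\lesssim P(I)+o(1),$$
and so $P(I)\ge c$. Let $Y$ consist of $\J$, of the point $o$, and of a maximal $2\rho$-separated family of such points $x$. All the bad points lie in $Y_{2\rho}$, and the cardinality $N$ of $Y$ satisfies
\begin{equation}\label{N}
N\lesssim1+P(Y_\rho)\lesssim\Lambda .
\end{equation}

Put $r:=R/\sqrt N$, which is much larger than $\rho$. Let $\psi$ be a cutoff on $\Gamma$ at scale $r$, with $0\le\psi\le1$, equal to $1$ on $Y_r$ and supported in $Y_{3r}$. Inside each segment $\Sigma$ between consecutive crossings, fix a smooth bump $\varphi_\Sigma$ of unit integral, independent of $\ep$. Define $\xi$ by
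$$\xi'=\psi-\sum_\Sigma\Big(\int_\Sigma\psi\Big)\varphi_\Sigma .$$
We normalize it to vanish at all the crossings of each line, or at one point if the line has no crossing. Then $X=x-p$ on $\Gamma\cap B_r(p)$ for $p\in\J$, so $\xi$ is $r$-admissible. Moreover,
$$\|\xi\|_\infty+\|\xi'\|^2\lesssim Nr,\qquad\int\xi'dP\ge P(Y_r)-CNr\Lambda .$$

We use \eqref{pohoeq} with a decomposition that is almost optimal for $\omega(R)$. Thus $\|g'\|^2\lesssim1/R$ and $\|h\|^2\lesssim R$. The first and third terms on the right are $O(Nr/R)$ and $O(R/r)$, that is, $O(\sqrt N)$.

For the second term we use \eqref{kappa}. On $\{d\le Nr\}$ the kernel $\partial_y\kappa$ has operator norm $O(\log(2N))$, by Schur's test. On $\{d>Nr\}$, the kernel $|\xi'(y)|/d$ has bounded Hilbert--Schmidt norm, and $\|\xi\|_\infty/d^2$ passes Schur's test with a bounded constant. So the second term is also $O(\sqrt N)$.

For the last term we apply Lemma \ref{osc}(d) at scale $Nr$. It gives $|\la F,\xi v'\ra|\lesssim Nr\sqrt{\Lambda/\ep}\lesssim\Lambda\ep^{1/6}$.

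Altogether $P(Y_r)\lesssim\sqrt N$. By \eqref{N}, $N\le C$, and so $P(Y_r)\le C$. Lemma \ref{step}, with $2\rho$ in place of $\rho$, gives $P(\Gamma\setminus Y_r)\lesssim\rho\Lambda/r=o(1)$. Hence $|P|\le C$, and $\ep\|Lv\|^2\le C$ by \eqref{Lv}.
\medskip

\noindent\emph{Step 2: the oscillation at scale $\ep$ is bounded.}
Now let $\rho=\lambda\ep$, where $\lambda\ge1$ is a constant to be chosen. The implicit constants in this step do not depend on $\lambda$. Put $\Xi^2:=1+\omega(\rho)^2/\lambda$. By Lemma \ref{osc}(d), \eqref{sqrtW} and Step 1,
\begin{equation}\label{Xi}
\ep\int_{\Gamma\setminus\J_\rho}|v'|^2\lesssim\Xi^2,\qquad\int_{\Gamma\setminus\J_\rho}|\Phi(v)'|\lesssim\Xi .
\end{equation}
Consider a line through a crossing, with $s$ measured from the crossing, and let $c_\pm:=\Phi(v(\pm\rho))$. By \eqref{Xi}, $|v-c_\pm|\lesssim\Xi$ for $\rho<\pm s<R$. We apply Lemma \ref{osc}(b) on $(-R,R)$, using \eqref{good}, and then on $(-2\rho,2\rho)$. This gives
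$$|c_+-c_-|\lesssim\Xi,\qquad\int_{-\rho}^\rho|v-c_+|^2\lesssim\rho\,(\omega(\rho)^2+\Xi^2)\lesssim\lambda\rho\,\Xi^2 .$$
Let $g_0$ be equal to $c_+$ on each such interval $(-\rho,\rho)$ and to $\Phi(v)$ elsewhere. Then $\int|g_0'|\lesssim\Xi$ and $\|v-g_0\|^2\lesssim\lambda\rho\,\Xi^2$. By Lemma \ref{osc}(a), $\omega(\lambda\rho)\lesssim\Xi$. Hence, by Lemma \ref{osc}(c),
$$\omega(\rho)^2\lesssim\Xi^2+\lambda\rho\|Lv\|^2\lesssim\lambda^2+\omega(\rho)^2/\lambda .$$
We fix $\lambda$ so large that the last term can be absorbed. Then $\omega(\rho)\le C$, and \eqref{Xi} completes the proof of \eqref{H1}.
\medskip

\noindent\emph{Step 3: conclusion.}
By \eqref{H1}, $|v(s)-v(t)|^2\lesssim|s-t|/\ep$ on each component of $\Gamma\setminus\J_\rho$. So every bad point outside $\J_{2\rho}$ is the center of an interval $I$ of radius $\ep$ with $P(I)\ge c$. Since $|P|\le C$, all the bad points lie in $Y_{2\rho}$, for a new set $Y\supset\J$ with at most $C$ points. We apply Lemma \ref{step} at scale $2\rho$, where $\Omega\le C$, and add the jumps of $\vs$ to $Y$. This gives \eqref{approx}; for $r<16\rho$ the bound on $P$ follows from $|P|\le C$. The proposition is proved.\qed

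\end{document}
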